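\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\title[Positive polygons and sextic differentials]{Positive polygons, sextic differentials and the Cartan-Engel distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

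\begin{document}

\begin{abstract}
A polynomial sextic differential of degree $k$ on the complex plane determines an almost complex curve in the pseudosphere of imaginary split octonions. The curve is bounded at infinity by a closed $(k+6)$-gon whose sides are rigid curves of the Cartan-Engel distribution. P.~Evans conjectured that the resulting map of moduli spaces is a homeomorphism onto its image. We prove this and determine the image. It consists of the polygons satisfying an explicit set of inequalities or, equivalently, of those that can be deformed to a certain regular trajectory of a ball rolling on a ball of three times its radius. This is the $\mathrm{G}_2$ counterpart of the theorem of Dumas and Wolf on cubic differentials and convex polygons.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

Two families of objects, each depending on $2n-14$ real parameters, are compared in this article: (1) closed $n$-gons made of rigid curves of the Cartan-Engel distribution, up to the action of $\mathrm{G}_2$, and (2) polynomial sextic differentials of degree $n-6$ on $\C$, up to affine changes of variable. Evans \cite{E} constructed a map from (2) to (1) and conjectured that it is a homeomorphism onto its image. We prove the conjecture, and find the image, by studying (3) a moving frame on the plane with values in $\mathrm{G}_2$.

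The present section introduces (1) and (2) and states the main result, Theorem \ref{thm:main}. Section \ref{sec:frame} introduces (3) and reduces the main result to two propositions. Proofs are in Section \ref{sec:proofs}. Two analytic tools of a standard kind are proved in the appendices, in the uniform versions that we need.

\subsection{Positive polygons}\label{ss:pol}

Let $V$ be the 7-dimensional space of imaginary split octonions, with its inner product $\la\ ,\ \ra$ of signature $(3,4)$ and its cross product $x\times y=\mathrm{Im}(xy)$. The automorphism group $G$ of this structure is the connected non-compact simple Lie group $\mathrm{G}_2$. The null lines in $V$ form a quadric $Q\subset\R\mathrm{P}^6$. For a null vector $v\neq0$, the space
$$\Ann(v)=\{y\in V\mid v\times y=0\}$$
is 3-dimensional, totally null, and contains $v$. These spaces define the Cartan-Engel distribution on $Q$. Its rigid curves are the \emph{horizontal lines}, that is, the projective lines spanned by two null vectors with zero cross product.

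\begin{definition}
A \emph{horizontal $n$-gon} is an $n$-periodic sequence of points $p_i=[v_i]\in Q$ such that $v_{i-1},v_i,v_{i+1}$ is a basis of $\Ann(v_i)$ for every $i$. An $n$-periodic choice of the vectors $v_i$ is a \emph{lift}.
\end{definition}

These are the `annihilator polygons' of \cite{E}. They are also the closed non-degenerate horizontal polygons of Bor and Hern\'andez Lamoneda \cite{BH}, who showed that they exist exactly for $n\geq6$. In \cite{BH} they are identified with closed trajectories of a ball rolling along a spherical polygon on a ball of three times its radius and, generically, with `dancing pairs' of plane polygons.

Given a lift, put
\begin{equation}\label{eq:PL}
P_{i,j}=\la v_i,v_j\ra,\qquad L_{i,j}=P_{i,j}P_{i+1,j+1}-P_{i,j+1}P_{i+1,j}.
\end{equation}
Thus $P$ pairs two vertices and $L$ pairs two sides. Both are symmetric in $i,j$, and both vanish when $|i-j|\le2$.

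\begin{definition}
A horizontal $n$-gon is \emph{positive} if it has a lift with
$$P_{i,j}>0,\quad L_{i,j}>0\qquad\text{whenever } 3\le j-i\le n-3.$$
The quotient by $G$ of the space of positive $n$-gons is denoted by $\cP_n$.
\end{definition}

\begin{example}[Regular polygons]\label{ex:reg}
The group $G$ contains a circle $\{R_\theta\}$, described in Section \ref{ss:compact}, which fixes a vector $\nu_0$ with $\la\nu_0,\nu_0\ra=1$ and rotates three mutually orthogonal planes $V_1,V_2,V_3\subset\nu_0^\perp$ by the angles $\theta,2\theta,3\theta$. The plane $V_2$ is positive definite and the other two are negative definite. We call a horizontal $n$-gon \emph{regular} if $p_{i+1}=R_{2\pi/n}\,p_i$ for all $i$. In the rolling picture the fixed ball sits in $\R\nu_0\oplus V_2$, so the moving ball follows a regular spherical $n$-gon which winds twice around its center. These are the examples labelled $(n,2,4)$ in \cite{BH}.
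\end{example}

\begin{theorem}\label{thm:pol}
Let $n\geq7$.
\begin{enumerate}
\item[(a)] The positive $n$-gons form an open and closed subset of the space of horizontal $n$-gons.
\item[(b)] Regular $n$-gons are positive.
\item[(c)] The space of positive $n$-gons is $G$-equivariantly homeomorphic to $G\times\cP_n$. There is a continuous, injective and proper map $\chi:\cP_n\to\R^{2n-14}$.
\end{enumerate}
\end{theorem}

The map $\chi$ is explicit; see Equation \eqref{eq:chi}.

\subsection{Sextic differentials and almost complex curves}

The pseudosphere $\{\nu\in V\mid\la\nu,\nu\ra=1\}$ carries the almost complex structure $y\mapsto\nu\times y$. Let $q\neq0$ be a polynomial, regarded as the sextic differential $q(z)\,dz^6$. The Toda equations
\begin{equation}\label{eq:toda0}
\begin{aligned}
\partial\bar\partial\log f_1&=2f_1-2f_2,\\
\partial\bar\partial\log f_2&=4f_2-3f_1-|q|^2f_1^{-3}f_2^{-2},
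\end{aligned}
\end{equation}
where $\partial=\partial/\partial z$, have exactly one positive solution on $\C$. They are the integrability conditions for an almost complex curve $\nu_q$, from $\C$ to the pseudosphere, which is determined up to the action of $G$. We recall its construction in Section \ref{ss:compact}. Conventions in the literature differ by a constant factor in $q$, which has no effect on the results.

\begin{theorem}[Evans \cite{E}]\label{thm:evans}
Let $q$ be monic of degree $k$, and let $n=k+6$. There is a horizontal $n$-gon $\Gamma(q)=(p_i)$ such that $[\nu_q(z)]\to p_i$ whenever $z\to\infty$ and $\arg z$ tends to a limit at distance less than $\pi/n$ from $2\pi i/n$.
\end{theorem}

We include a proof, since we need several of its by-products. One of them is that $\Gamma(q)$ depends continuously on $q$.

\subsection{The main theorem}

Let $\cS_k\cong\C^{k-1}$ be the space of monic polynomials of degree $k\geq1$ whose roots add up to zero.

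\begin{theorem}[main]\label{thm:main}
Let $k\geq1$ and $n=k+6$. The polygon $\Gamma(q)$ is positive for every $q\in\cS_k$, and
$$\cS_k\to\cP_n,\qquad q\mapsto[\Gamma(q)],$$
is a homeomorphism. So is $\chi:\cP_n\to\R^{2n-14}$.
\end{theorem}

Every polynomial sextic differential of degree $k$ is affinely equivalent to an element of $\cS_k$. This element is unique up to the rotations $z\mapsto e^{2\pi\ii m/n}z$, which shift the labels of $\Gamma(q)$ cyclically. Dividing by $\Z/n$ gives the statement conjectured in \cite{E}.

\begin{cor}[Evans' conjecture]
The map from polynomial sextic differentials of degree $k\geq 1$, modulo affine changes of variable, to cyclically ordered annihilator $(k+6)$-gons, modulo $G$, is a homeomorphism onto its image.
\end{cor}

By Theorems \ref{thm:pol} and \ref{thm:main}, the positive $n$-gons form a connected component of the space of horizontal $n$-gons. We shall see that $\Gamma(z^k)$ is regular. So the image can also be described in terms of rolling.

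\begin{cor}
For a horizontal $n$-gon with $n\geq7$, the following are equivalent: it bounds a polynomial almost complex curve; it is positive; it can be deformed, through horizontal $n$-gons, to a regular rolling trajectory as in Example \ref{ex:reg}.
\end{cor}

\medskip\noindent\textbf{Earlier work.}
Polynomial differentials and polygons were linked by Han, Tam, Treibergs and Wan \cite{HTTW}, for harmonic maps to the hyperbolic plane. Dumas and Wolf \cite{DW} proved the analog of Theorem \ref{thm:main} for $\mathrm{SL}_3(\R)$, with cubic differentials and convex polygons. Tamburelli and Wolf \cite{TW} treated $\mathrm{Sp}_4(\R)$, with quartic differentials and light-like polygons. Among the split simple groups of rank 2, this left $\mathrm{G}_2$. In the first two cases a maximum principle shows that the surface is determined by its boundary. We know of no such principle for $\nu_q$, whose normal bundle is indefinite. We prove instead that $q\mapsto[\Gamma(q)]$ is locally injective and proper. The argument does not address boundary curves other than polygons.

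We study the polygons by themselves, through the algebra of their consecutive vertices, and start from the regular ones, which appear in \cite{BH} and for which everything reduces to the powers of one rotation. Several ingredients are borrowed. The frame of Section \ref{sec:frame} is Baraglia's \cite{Ba}. Existence and uniqueness for the Toda equations are known \cite{LM,E}. Equation \eqref{eq:T} belongs to the family of determinantal identities of Fomin and Zelevinsky \cite{FZ}. Section \ref{ss:inj} adapts to the plane Labourie's infinitesimal rigidity of closed cyclic surfaces \cite{L}; see also \cite{CT,N}.

\section{The moving frame}\label{sec:frame}

The frame has two descriptions. One is adapted to a compact torus in $G$ and is valid on the whole plane. The other is adapted to a split torus and is useful far from the zeros of $q$.

\subsection{First description: a compact torus}\label{ss:compact}

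Let $\g_\C$ be the complex simple Lie algebra of type $\mathrm{G}_2$. Let $\alpha_1$ (short) and $\alpha_2$ (long) be simple roots, and let $\alpha_0=-3\alpha_1-2\alpha_2$ be the lowest root. Denote the real span of the coroots $H_\alpha$ by $\h$, and define $\rho\in\h$ by $\alpha_1(\rho)=\alpha_2(\rho)=1$.

Fix a compact real form containing $\ii\h$, and an invariant Hermitian norm on $\g_\C$. Write the conjugation of this real form as $X\mapsto-X^*$, so that $\ad X^*$ is the adjoint of $\ad X$. Choose root vectors $E_0,E_1,E_2$ for $\alpha_0,\alpha_1,\alpha_2$ with $[E_i,E_i^*]=H_{\alpha_i}$.

The eigenvalues of $\ad\rho$, taken mod 6, define a grading $\g_\C=\bigoplus_{m\in\Z/6}\g_m$, with
$$\g_0=\h\otimes\C,\qquad \g_1=\C E_0\oplus\C E_1\oplus\C E_2 .$$
For $X\in\g_m$ put $\bar X=(-1)^{m+1}X^*\in\g_{-m}$. The fixed set of this conjugation is the non-compact real form, which we identify with the Lie algebra $\g$ of $G$. Then $T=\exp(\ii\h)$ is a compact torus in $G$. The circle of Example \ref{ex:reg} is $R_\theta=\exp(\ii\theta\rho)$, and $\nu_0$ spans the fixed line of $T$.

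Identify $\h$ with its dual so that long roots have squared length 2. For a function $u:\C\to\h$ set
\begin{equation}\label{eq:omega}
\begin{aligned}
\varphi&=\Ad(e^{u/2})\big(E_1+\sqrt2\,E_2+qE_0\big),\\
A&=\tfrac12\big(\partial u\,dz-\bar\partial u\,d\bar z\big),\\
\omega&=A+\varphi\,dz+\bar\varphi\,d\bar z .
\end{aligned}
\end{equation}
The form $\omega$ has values in $\g$. The connection $\nabla=d+\ad A$ is unitary, preserves the grading, and satisfies $\nabla_{\bar z}\varphi=\nabla_z\bar\varphi=0$. Hence $\omega$ is flat if and only if $\partial\bar\partial u=[\varphi,\bar\varphi]$, that is,
\begin{equation}\label{eq:toda}
\partial\bar\partial u=\operatorname{grad}W_q(u),\qquad
W_q(u)=3e^{\alpha_1(u)}+2e^{\alpha_2(u)}+|q|^2e^{\alpha_0(u)}.
\end{equation}
With $f_i=e^{\alpha_i(u)}$, this is the system \eqref{eq:toda0}.

\begin{definition}
The \emph{frame} of $q$ is the map $\Phi:\C\to G$ with $\Phi^{-1}d\Phi=\omega$ and $\Phi(0)=1$, where $u$ solves \eqref{eq:toda}. The curve of $q$ is $\nu_q=\Phi\nu_0$.
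\end{definition}

The construction does not depend on the coordinate. Let $x$ be another local holomorphic coordinate. Express $q\,dz^6$ in it, and replace $u$ by $u-\log|dx/dz|^2\rho$. Then \eqref{eq:omega} becomes the Maurer-Cartan form of $\Phi R_{-\psi}$, where $\psi=\arg(dx/dz)$, and $\nu_q$ is unchanged.

\subsection{Second description: a split torus}\label{ss:split}

Away from the zeros of $q$ we use a \emph{natural coordinate} $x=\int q^{1/6}dz$. The \emph{flat metric} $|dx|^2$ extends to a complete metric on $\C$, with cone angles greater than $2\pi$ at the zeros. In a natural coordinate $q$ becomes 1, while $u$ and $\Phi$ become
$$w=u-\tfrac13\log|q|\,\rho,\qquad \Psi=\Phi R_{-\psi}.$$
The function $W_1$ has its minimum at 0, and $w$ stays close to this minimum.

\begin{prop}\label{prop:toda}
For each polynomial $q\neq0$, Equation \eqref{eq:toda} has exactly one solution on $\C$. If polynomials $q_N$ of bounded degree converge to $q\neq0$, the solutions converge smoothly on compact sets. There are universal constants $C,\delta>0$ such that, at flat distance $s\geq1$ from the zeros, $w$ and its first two derivatives in a natural coordinate are bounded by $Ce^{-\delta s}$.
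\end{prop}

This is proved in Appendix \ref{app:toda}. From now on $C$ and $\delta$ denote positive constants which may change from line to line. Put $\varphi_*=E_1+\sqrt2E_2+E_0$. Then
\begin{equation}\label{eq:Psi}
\Psi^{-1}d\Psi=d\Lambda+\cE,\qquad \Lambda(x)=x\varphi_*+\bar x\bar\varphi_*,\qquad|\cE|\le Ce^{-\delta s}\quad(s\geq1).
\end{equation}

Since $[\varphi_*,\bar\varphi_*]=0$, the image $\fa$ of $\Lambda$ consists of commuting self-adjoint elements. So it is a split Cartan subalgebra of $\g$. Its roots are real on $\fa$, so none of them vanishes on $\varphi_*$. Therefore
\begin{equation}\label{eq:cent}
\text{the centralizer of $\varphi_*$ in $\g_\C$ is }\ \C\varphi_*\oplus\C\bar\varphi_*\subset\g_1\oplus\g_{-1}.
\end{equation}

We have $\Ad(R_{\pi/3})\varphi_*=e^{\pi\ii/3}\varphi_*$. So the eigenvalues of $\varphi_*$ on $V\otimes\C$ are 0 and six numbers $\mu e^{-\pi\ii j/3}$. We fix the phase of $E_0$ so that $\mu>0$. Thus there are $e_j\in V$, $j\in\Z/6$, with
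\begin{equation}\label{eq:eig}
\Lambda(re^{\ii\theta})\,e_j=2\mu r\cos(\theta-j\pi/3)\,e_j .
\end{equation}
The element $R_{\pi/3}$ fixes $\nu_0$ and permutes the lines $[e_j]$ cyclically. Since $\varphi_*\nu_0\neq0$, the vector $\nu_0$ has a non-zero component along every $e_j$.

A direction $\theta$ is \emph{generic} if $\theta\notin\frac\pi6\Z$, that is, if no root vanishes on $\Lambda(e^{\ii\theta})$. This does not depend on the choice of natural coordinate. Along rays we integrate \eqref{eq:Psi} with the following form of Levinson's theorem \cite{CL}, proved in Appendix \ref{app:ode}.

\begin{lemma}\label{lem:ode}
Let $h\in\fa$, and let $\Psi:[0,\infty)\to G$ satisfy $\Psi^{-1}\Psi'=h+\cE(r)$ with $|\cE(r)|\le Ce^{-\delta r}$. Then there are $g\in G$ and $\delta'>0$ such that
$$\Psi(r)=g\,e^{rh}\big(1+O(e^{-\delta'r})\big).$$
If maps $\Psi_N$ satisfy the hypothesis with the same $h,C,\delta$, and converge to $\Psi$ in $C^1$ on compact sets, then the corresponding elements can be chosen so that $g_N\to g$.
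\end{lemma}

\subsection{From the frame to the main theorem}

The next two propositions carry most of the weight. They make sense once we know that $\Gamma(q)$ is positive, so we check this first.

Let $q=z^k$ and $\eta=e^{2\pi\ii/n}$. By uniqueness, $u$ is rotationally symmetric. The substitution $z\mapsto\eta z$ multiplies the $E_1$ and $E_2$ components of $\varphi\,dz$ by $\eta$, and the $E_0$ component by $\eta^{k+1}=\eta^{-5}$. So it changes $\omega$ to $\Ad(R_{2\pi/n})\omega$. It follows that $\nu_q(\eta z)=R_{2\pi/n}\nu_q(z)$, so $\Gamma(z^k)$ is regular. Now $\cS_k$ is connected and $\Gamma$ is continuous. By parts (a) and (b) of Theorem \ref{thm:pol}, \emph{every $\Gamma(q)$ is positive}.

\begin{prop}\label{prop:inj}
The map $\cS_k\to\cP_n$ is locally injective.
\end{prop}

\begin{prop}\label{prop:proper}
The map $\cS_k\to\cP_n$ is proper.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
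Let $F:\cS_k\to\R^{2n-14}$ be the composition of our map with $\chi$. It is continuous, locally injective and proper. Its source and target are Euclidean spaces of the same dimension, $2k-2$. By invariance of domain $F$ is a local homeomorphism. Being proper, it is a covering, and hence a homeomorphism. Since $\chi$ is injective, both factors of $F$ are bijective. Their inverses are continuous, because each is a composition of $F^{-1}$ with the other factor.
\end{proof}

\section{Proofs}\label{sec:proofs}

We use the following standard facts; see \cite{VM,BaH}.

\begin{enumerate}
\item[(i)] For all $x,y,z\in V$,
$$x\times(y\times z)+y\times(x\times z)=-2\la x,y\ra z+\la x,z\ra y+\la y,z\ra x.$$
\item[(ii)] If $x,v,y$ is a basis of $\Ann(v)$, then $x\times y$ is a non-zero multiple of $v$.
\item[(iii)] The points of $Q$ and the horizontal lines form a generalized hexagon, the building of $G$. Its apartments are the horizontal hexagons, and $([e_j])$ is one of them. Two points are opposite vertices of a horizontal hexagon if and only if they are not orthogonal. A chain $p_0,\ell_0,\dots,p_3,\ell_3$ of successively incident points and horizontal lines, without backtracking, extends to a unique horizontal hexagon.
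\item[(iv)] $G$ acts transitively on labelled horizontal hexagons. The stabilizer of $([e_j])$ acts simply transitively on pairs of non-zero multiples of $e_0,e_1$. The stabilizer of a point together with a horizontal line through it is a Borel subgroup.
\end{enumerate}

\subsection{Theorem \ref{thm:pol}}

By (ii), a lift of a horizontal polygon satisfies
$$v_{i-1}\times v_{i+1}=c_iv_i,\qquad c_i\neq0.$$

\begin{lemma}
For all $i,j$,
\begin{gather}
2P_{i,i+3}=c_{i+1}c_{i+2},\qquad L_{i,i+3}=P_{i,i+3}P_{i+1,i+4},\label{eq:three}\\
L_{i-1,j-1}L_{i,j}=L_{i-1,j}L_{i,j-1}+\tfrac12c_ic_jP_{i,j}^3.\label{eq:T}
\end{gather}
\end{lemma}

\begin{proof}
Apply (i) with $x=v_i$, $y=v_{i+3}$, $z=v_{i+1}$. It gives $v_i\times(v_{i+1}\times v_{i+3})=2P_{i,i+3}v_{i+1}$, and the left side is $c_{i+1}c_{i+2}v_{i+1}$. The second formula in \eqref{eq:three} holds because $P_{i+1,i+3}=0$.

Next let $x,v,y$ and $x',v',y'$ be bases of $\Ann(v)$ and $\Ann(v')$, with $x\times y=cv$ and $x'\times y'=c'v'$. Let $M$ be the $3\times3$ matrix of inner products between the two bases. We claim that
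$$\det M=\tfrac12\,cc'\la v,v'\ra^2 .$$
If $[v],[v']$ are fixed and the bases are changed, both sides are multiplied by the same factor. Non-orthogonal pairs $([v],[v'])$ form a single dense $G$-orbit, by (iii) and (iv). So it is enough to check one such pair. Take $v=v_i$ and $v'=v_{i+3}$, with the bases given by their neighbors. Then $M$ is triangular, with determinant $P_{i-1,i+2}P_{i,i+3}P_{i+1,i+4}$, and the claim follows from \eqref{eq:three}.

Finally take $v=v_i$ and $v'=v_j$. The Desnanot-Jacobi identity reads $P_{i,j}\det M=L_{i-1,j-1}L_{i,j}-L_{i-1,j}L_{i,j-1}$, which is \eqref{eq:T}.
\end{proof}

\noindent\textbf{Proof of part (a).}
Openness is clear. Consider a lift satisfying the positivity inequalities. By \eqref{eq:three}, all the $c_i$ have the same sign. For $3\le d\le n-3$ put
$$a_d=\prod_{i\in\Z/n}P_{i,i+d},\qquad b_d=\prod_{i\in\Z/n}L_{i,i+d}.$$
For $4\le d\le n-4$, Equations \eqref{eq:PL} and \eqref{eq:T} give $a_d^2>a_{d-1}a_{d+1}$ and $b_d^2>b_{d-1}b_{d+1}$. So $\log a_d$ and $\log b_d$ are concave in $d$. Since $a_{n-3}=a_3$ and $b_{n-3}=b_3$,
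\begin{equation}\label{eq:conc}
a_d\geq a_3,\qquad b_d\geq b_3 .
\end{equation}
Now let positive polygons converge to a horizontal polygon. Scale their lifts to unit vectors for some auxiliary norm and pass to a convergent subsequence. The limit lift has $P_{i,j}\geq0$ and $L_{i,j}\geq0$, and satisfies \eqref{eq:conc}. It has $a_3,b_3\neq0$ by \eqref{eq:three}. So no factor of any $a_d$ or $b_d$ vanishes, and the limit is positive.

\medskip\noindent\textbf{Proof of part (b).}
Use the lift $v_i=R_{2\pi i/n}v_0$. Then $P_{i,i+d}=f(2\pi d/n)$, where
$$f(\theta)=\la v_0,R_\theta v_0\ra=\beta_0-\beta_1\cos\theta+\beta_2\cos2\theta-\beta_3\cos3\theta,\qquad\beta_m\geq0 .$$
This is a polynomial of degree at most 3 in $\cos\theta$, and it vanishes at $\theta=0,2\pi/n,4\pi/n$. Hence
$$P_{i,i+d}=32\beta_3\prod_{m=0}^2\sin\frac{\pi(d-m)}n\,\sin\frac{\pi(d+m)}n .$$
By \eqref{eq:three}, $\beta_3\neq0$. So $P_{i,i+d}>0$ for $3\le d\le n-3$. In the same range $L_{i,i+d}>0$, as one sees by applying $\sin^2t>\sin(t-\pi/n)\sin(t+\pi/n)\geq0$ to each of the six factors.

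\medskip\noindent\textbf{Proof of part (c).}
Two lifts satisfying the positivity inequalities differ by factors $\lambda_i$ with $\lambda_i\lambda_{i+4}>0$ and $\lambda_{i+1}\lambda_{i+4}>0$, since $n\geq7$. So the $\lambda_i$ have a common sign. We fix it by requiring $c_i>0$.

Rescaling multiplies $c_i$ by $\lambda_{i-1}\lambda_{i+1}/\lambda_i$, so we can arrange that $c_1=\dots=c_{n-2}=1$. The rescalings preserving these conditions are parametrized by $\lambda_0,\lambda_1>0$. They multiply $P_{0,4}$ by $\lambda_0/\lambda_1$ and $L_{0,4}$ by $\lambda_0^2/\lambda_1$. Thus every positive polygon has a unique \emph{normal lift}, which satisfies the positivity inequalities and
$$c_1=\dots=c_{n-2}=1,\qquad P_{0,4}=L_{0,4}=1.$$
It depends continuously and $G$-equivariantly on the polygon. Using it, define
\begin{equation}\label{eq:chi}
\chi=\big(\log P_{0,j},\ \log L_{0,j}\big)_{5\le j\le n-3}.
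\end{equation}

The vector $v_4'=v_4-2v_3$ spans the only point of the side $p_3p_4$ that is orthogonal to $p_0$. By (iii), the points $p_0,p_1,p_2,p_3,[v_4']$ are consecutive vertices of a unique horizontal hexagon. By (iv), a unique $g\in G$ takes this hexagon to $([e_j])$ and $v_0,v_1$ to $e_0,e_1$. The conditions $c_1=c_2=c_3=1$ then determine $gv_2,gv_3,gv_4$. So all the 5-tuples $(v_0,\dots,v_4)$ lie in one free orbit of $G$. Orbits of an algebraic action are locally closed, so $g$ depends continuously on the polygon. This proves the first assertion. It also identifies $\cP_n$ with the set of normal lifts whose first five vectors are a fixed 5-tuple.

The value of $\chi$ determines all the $P_{0,j}$, since $P_{0,n-2}=P_{0,n-1}=0$. It also determines all the $P_{1,j}$, by $P_{1,4}=\frac12$, $P_{1,n-1}=0$ and
$$P_{1,j+1}=\frac{L_{0,j}+P_{0,j+1}P_{1,j}}{P_{0,j}},\qquad4\le j\le n-3 .$$
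For $4\le j\le n-2$, the vector $y=v_{j+1}\in\Ann(v_j)$ solves the linear system
\begin{equation}\label{eq:rec}
v_{j-1}\times y=v_j,\qquad\la v_0,y\ra=P_{0,j+1},\qquad\la v_1,y\ra=P_{1,j+1}.
\end{equation}
The first equation determines $y$ modulo $v_{j-1},v_j$. The other two then determine $y$, because $L_{0,j-1}\neq0$. Hence $\chi$ is injective.

Suppose that the values of $\chi$ on a sequence of polygons converge. By induction on $j$, the systems \eqref{eq:rec} converge to non-singular systems. So all the $v_j$ converge to non-zero vectors. The numbers $c_{n-1}=2P_{0,n-3}$ and $c_{n-1}c_0=2P_{1,n-2}$ have positive limits. Thus all the $c_i$ are non-zero in the limit, and the limit is a horizontal polygon. By part (a) it is positive. Hence $\chi$ is proper. \qed

\subsection{Theorem \ref{thm:evans}}\label{ss:evans}

The estimates in this subsection are uniform for $q$ in a compact set of monic polynomials of degree $k$.

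On the universal cover of the exterior of a large disc, take the branch $q^{1/6}\sim z^{k/6}$, and let $x$ be its primitive from a fixed base point. With $y=(6/n)z^{n/6}$ we have $dx/dy\to1$ at infinity. Fix $\theta_0\in\R$. Then $x$ is injective on a distant half-plane $\mathrm{Re}(e^{-\ii\theta_0}y)>C$. For $r_0$ large, the image contains the sector
\begin{equation}\label{eq:sector}
S=\{\,|x|\geq r_0,\ |\arg x-\theta_0|\le1\,\},
\end{equation}
together with the disc of radius $|x|/4$ about each $x\in S$. So on $S$ we have \eqref{eq:Psi} with $|\cE|\le Ce^{-\delta|x|}$, and $\arg z=(6/n)\arg x+o(1)$.

Apply Lemma \ref{lem:ode} on the ray $\arg x=\theta_0$, and write $\Psi=g\,e^{\Lambda}(1+K)$ on $S$. Then $K$ decays exponentially along this ray, and
$$dK=[K,d\Lambda]+(1+K)\cE .$$
By Gronwall's inequality along the arcs $|x|=\mathrm{const}$, we get $K\to0$ in a narrower sector $|\arg x-\theta_0|<\eps$. Let $x\to\infty$ with $\arg x\to\theta$, where $|\theta-\theta_0|<\eps$. By \eqref{eq:eig},
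\begin{equation}\label{eq:lim}
\begin{aligned}
[\nu_q]=[\Psi\nu_0]&\to g[e_i]&&\text{if }\ |\theta-i\pi/3|<\pi/6,\\
\Psi[e_i\wedge e_{i+1}]&\to g[e_i\wedge e_{i+1}]&&\text{if }\ i\pi/3<\theta<(i+1)\pi/3 .
\end{aligned}
\end{equation}
Since $\theta_0$ is arbitrary, each limit exists and is locally constant on the whole indicated interval. So it is constant there. Call the first limit $p_i$ and the second $\ell_i$.

Taking $\theta_0=(2i+1)\pi/6$ shows that $p_i,p_{i+1}$ are distinct points of the horizontal line $\ell_i$. Taking $\theta_0=i\pi/3$ shows that $\ell_{i-1}\neq\ell_i$. In terms of $z$, the interval belonging to $p_i$ is $|\arg z-2\pi i/n|<\pi/n$, so $p_{i+n}=p_i$. Thus $(p_i)$ is a horizontal $n$-gon. \qed

\medskip
By Proposition \ref{prop:toda} and the last assertion of Lemma \ref{lem:ode}, the polygon $\Gamma(q)$ depends continuously on $q$. Here are two more consequences of the proof.

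\begin{lemma}\label{lem:bounded}
Let $q,\hat q$ be monic of degree $k$, with $\Gamma(q)=\gamma\,\Gamma(\hat q)$ for some $\gamma\in G$. Regard their frames $\Psi,\hat\Psi$ as functions on the sector \eqref{eq:sector}, each through its own natural coordinate. Then $\Psi^{-1}\gamma\hat\Psi$ is bounded on every ray $\arg x=\theta$ with $\theta$ generic.
\end{lemma}

\begin{proof}
Let $h=\Lambda(e^{\ii\theta})$, and let $g,\hat g$ be given by Lemma \ref{lem:ode} on the ray. By \eqref{eq:lim}, the element $b=g^{-1}\gamma\hat g$ preserves the top eigenline of $h$ and the sum of its two top eigenlines. By (iv), $b$ lies in the Borel subgroup whose roots are positive on $h$. So $e^{-rh}be^{rh}$ is bounded for $r\geq0$.
\end{proof}

\begin{lemma}\label{lem:rays}
Let $q$ be a non-constant polynomial. Along a geodesic ray of the flat metric which misses the zeros and has a generic direction, $[\nu_q]$ converges to a vertex of the polygon of $q$. For each vertex there are a starting point and an open interval of generic directions for which the rays miss the zeros and lead to that vertex.
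\end{lemma}

\begin{proof}
We may assume that $q$ is monic. The ray leaves every compact set. Along it $dx/dr=e^{\ii\theta}$ and $dx/dy\to1$, so $y\sim re^{\ii\theta}$. Thus $\arg z$ tends to a limit inside one of the intervals of Theorem \ref{thm:evans}. For the second assertion, start far out in a sector \eqref{eq:sector} and use \eqref{eq:lim}.
\end{proof}

\subsection{Proposition \ref{prop:inj}}\label{ss:inj}

Suppose that $q_N\neq\hat q_N$ both converge to $q\in\cS_k$, and that $\Gamma(q_N)=\gamma_N\Gamma(\hat q_N)$ with $\gamma_N\in G$. By Theorem \ref{thm:pol}(c), $\gamma_N\to1$. We reach a contradiction in three steps:
\begin{enumerate}
\item[(1)] the difference of the two frames, rescaled, converges to a non-zero infinitesimal deformation;
\item[(2)] the $\g_2$-component of this deformation is bounded;
\item[(3)] an infinitesimal deformation with bounded $\g_2$-component vanishes.
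\end{enumerate}
Here $\g_2$ is the degree 2 part of the grading of Section \ref{ss:compact}.

\medskip\noindent\textbf{Step (1).}
Fix a large radius $R$, and put
$$\eps_N=\|\hat q_N-q_N\|+|\gamma_N-1|+\max_{|z|\le R}|\hat u_N-u_N| .$$
Then $0<\eps_N\to0$. On $|z|\geq R$ we have $\partial\bar\partial w_N=|q_N|^{1/3}\operatorname{grad}W_1(w_N)$, and likewise for $\hat w_N$. Let $\Delta$ be the Laplacian of the metric $|z|^{k/3}|dz|^2$, and let $r=(6/n)|z|^{n/6}$. Both $w_N$ and $\hat w_N$ are bounded by $Ce^{-\delta r}$, and $W_1$ is uniformly convex on bounded sets. So the function $f=|\hat w_N-w_N|$ satisfies
$$\Delta f\geq\kappa f-C\eps_Ne^{-\delta r}$$
wherever $f>0$, with $\kappa>0$ independent of $N$. Moreover $f\le C\eps_N$ on $|z|=R$, and $f\to0$ at infinity. We may assume that $\delta^2<\kappa$. Since $\Delta e^{-\delta r}\le\delta^2e^{-\delta r}$, the maximum principle gives
\begin{equation}\label{eq:diff}
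|\hat w_N-w_N|\le C\eps_Ne^{-\delta r}.
\end{equation}
By interior elliptic estimates, the same bound holds for the first derivatives on $|z|\geq R+1$.

In particular $(\hat u_N-u_N)/\eps_N$ is locally bounded, and by elliptic estimates so are its derivatives. Passing to a subsequence,
$$\frac{\hat q_N-q_N}{\eps_N}\to\dot q,\qquad\frac{\hat u_N-u_N}{\eps_N}\to\dot u,\qquad\frac{\Phi_N^{-1}\gamma_N\hat\Phi_N-1}{\eps_N}\to\zeta,$$
smoothly on compact sets. Here $\deg\dot q\le k-2$ and $\zeta$ has values in $\g$. By the definition of $\eps_N$,
\begin{equation}\label{eq:norm}
\|\dot q\|+|\zeta(0)|+\max_{|z|\le R}|\dot u|=1 .
\end{equation}
If $\dot\omega$ denotes the corresponding variation of \eqref{eq:omega}, then
\begin{equation}\label{eq:lin}
d\zeta+[\omega,\zeta]=\dot\omega .
\end{equation}
Write $\zeta=\sum\zeta_m$ with $\zeta_m\in\g_m$, so that $\zeta_{-m}=\bar\zeta_m$.

\medskip\noindent\textbf{Step (2).}
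Finitely many sectors \eqref{eq:sector} cover a neighborhood of infinity, so we work on one of them. Regard $\Psi_N$ and $\hat\Psi_N$ as functions of $x$, as in Lemma \ref{lem:bounded}. The point $z$ with natural coordinate $x$ depends smoothly on the polynomial, with derivative of polynomial growth in $|x|$. So \eqref{eq:diff} and Proposition \ref{prop:toda} give $|\hat\cE_N-\cE_N|\le C\eps_Ne^{-\delta|x|}$. Along the ray $x=re^{\ii\theta}$, the function
$$Z_N=(\Psi_N^{-1}\gamma_N\hat\Psi_N-1)/\eps_N$$
satisfies, with $h=\Lambda(e^{\ii\theta})$,
$$Z_N'+[h,Z_N]=B,\qquad B=Z_N\hat\cE_N-\cE_NZ_N+(\hat\cE_N-\cE_N)/\eps_N .$$
Thus $|B|\le Ce^{-\delta r}(1+|Z_N|)$.

Let $\theta$ be generic. By Lemma \ref{lem:bounded}, each $Z_N$ is bounded on the ray. We now make the bound uniform. Decompose $\mathrm{End}(V)$ into weight spaces for $\fa$. A component on which $\ad h$ has eigenvalue $\lambda$ is given by
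\begin{align*}
Z_N^\lambda(r)&=e^{-\lambda(r-r_0)}Z_N^\lambda(r_0)+\int_{r_0}^re^{-\lambda(r-t)}B^\lambda(t)\,dt&&\text{if }\lambda\geq0,\\
Z_N^\lambda(r)&=-\int_r^\infty e^{-\lambda(r-t)}B^\lambda(t)\,dt&&\text{if }\lambda<0 .
\end{align*}
The second formula uses boundedness. All the exponentials are at most 1. So, if $r_0$ is large,
$$\sup|Z_N|\le C|Z_N(r_0)|+C+\tfrac12\sup|Z_N|,$$
with $r_0$ and $C$ independent of $N$ and $\theta$. By Step (1), $Z_N$ converges on compact subsets of $S$ to a function $Z$. It follows that $Z$ is uniformly bounded on generic rays, and hence on $S$.

Now $Z$ and $\zeta$ differ by the variations of the point $z$ and of the factor $R_{-\psi}$:
$$Z=\Ad(R_\psi)\big(\zeta+\omega(\dot z)\big)-\ii\dot\psi\rho .$$
The extra terms lie in $\g_{-1}\oplus\g_0\oplus\g_1$. So the $\g_2$-components of $Z$ and $\zeta$ have the same norm, and $\zeta_2$ is bounded on $\C$.

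\medskip\noindent\textbf{Step (3).}
The $dz$ part of $\dot\omega$ lies in $\g_0\oplus\g_1$, and the $d\bar z$ part in $\g_0\oplus\g_{-1}$. So \eqref{eq:lin} contains the four equations
\begin{equation}\label{eq:four}
\begin{aligned}
\nabla_z\zeta_2&=-[\varphi,\zeta_1],&\qquad\nabla_{\bar z}\zeta_1&=-[\bar\varphi,\zeta_2],\\
\nabla_{\bar z}\zeta_2&=-[\bar\varphi,\zeta_3],&\nabla_z\zeta_3&=-[\varphi,\zeta_2].
\end{aligned}
\end{equation}
They give $\nabla_{\bar z}\nabla_z\zeta_2=[\varphi,[\bar\varphi,\zeta_2]]$ and $\nabla_z\nabla_{\bar z}\zeta_2=[\bar\varphi,[\varphi,\zeta_2]]$. Since $\bar\varphi=\varphi^*$,
$$\partial\bar\partial|\zeta_2|^2=|\nabla_z\zeta_2|^2+|\nabla_{\bar z}\zeta_2|^2+|[\varphi,\zeta_2]|^2+|[\bar\varphi,\zeta_2]|^2 .$$
A bounded subharmonic function on $\C$ is constant, so the four terms on the right vanish. By \eqref{eq:four} and $\bar\zeta_3=\zeta_3$, each of $\zeta_1,\zeta_2,\zeta_3$ commutes with $\varphi$.

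Where $q\neq0$, the element $\varphi$ is conjugate under $\exp\g_0$ to a non-zero multiple of $\varphi_*$. So \eqref{eq:cent} and continuity give
$$\zeta_2=\zeta_3=0,\qquad\zeta_1=Y\varphi .$$
The function $Y$ is smooth on $\C$, because the $E_1$-component of $\varphi$ never vanishes. It is holomorphic, because $\nabla_{\bar z}\zeta_1=0$. The $\g_1$-component of the $dz$ part of \eqref{eq:lin} now reads
\begin{equation}\label{eq:phidot}
\dot\varphi=\partial(Y\varphi)+[YA(\partial_z)-\zeta_0,\varphi].
\end{equation}

The function $\sum t_iE_i\mapsto\frac12t_0t_1^3t_2^2$ on $\g_1$ is homogeneous of degree 6 and invariant under $\exp\g_0$. Its value at $\varphi$ is $q$. Applying its differential to \eqref{eq:phidot} gives
$$\dot q=Yq'+6Y'q .$$
Equivalently, $6(Yq^{1/6})'=\dot q\,q^{-5/6}$. So $Y$ has polynomial growth, and is a polynomial. If $Y\neq0$ has degree $m$, then $Yq'+6Y'q$ has degree exactly $k+m-1$, whereas $\deg\dot q\le k-2$. Hence $Y=0$ and $\dot q=0$.

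Finally, the $E_1$ and $E_2$ components of \eqref{eq:phidot} say that $\alpha_i(\dot u)/2=-\alpha_i(\zeta_0)$ for $i=1,2$. The left side is real and the right side is imaginary, so $\dot u=\zeta_0=0$. Thus $\dot q$, $\dot u$ and $\zeta$ all vanish, contradicting \eqref{eq:norm}. \qed

\subsection{Proposition \ref{prop:proper}}

Suppose that $q_N\to\infty$ in $\cS_k$ while $[\Gamma(q_N)]$ converges in $\cP_n$. We shall extract a limit polygon with fewer than $n$ vertices, and then show that it must have $n$. We pass to subsequences freely.

\medskip\noindent\textbf{Step (1): a limit of lower degree.}
Choose a zero $z_N$ of $q_N$. Then choose $t_N>0$ so that the polynomial
$$\tilde q_N(z)=t_N^6\,q_N(z_N+t_Nz)$$
has norm 1. This is an affine change of variable, so $\tilde q_N$ has the same polygon as $q_N$, up to $G$. The $\tilde q_N$ converge to a polynomial $q_\infty\neq0$ with $q_\infty(0)=0$.

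Suppose that $q_\infty$ had degree $k$. Then $t_N$ would have a positive limit and the roots of $\tilde q_N$ would be bounded. The roots of $q_N$ would stay at bounded distance from each other, and they add up to zero, contrary to $q_N\to\infty$. So the polygon $\Gamma_\infty$ of $q_\infty$ is a positive $m$-gon with
$$7\le m<n .$$
By Proposition \ref{prop:toda}, the frames of $\tilde q_N$ converge to the frame of $q_\infty$, smoothly on compact sets.

\medskip\noindent\textbf{Step (2): each vertex of $\Gamma_\infty$ is a limit of vertices.}
Fix a vertex of $\Gamma_\infty$. Take a starting point $z_*$ and an interval of directions as in Lemma \ref{lem:rays}. Near $z_*$ choose natural coordinates for $\tilde q_N$ which converge to one for $q_\infty$.

The flat metric of $\tilde q_N$ is complete and simply connected, with cone angles greater than $2\pi$, so it is CAT(0) \cite{BrH}. The geodesics from $z_*$ to the zeros of $\tilde q_N$ start in at most $k$ directions, and we may assume that these converge. Choose $\theta$ in our interval, different from all their limits. For large $N$ it makes an angle of at least some $\beta\in(0,\pi/2)$ with each of these geodesics.

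Let $\sigma_N(r)$ be the ray from $z_*$ in direction $\theta$, for the metric of $\tilde q_N$. It misses the zeros. In a CAT(0) space an angle is at most its Euclidean comparison angle. So $\sigma_N(r)$ is at distance at least $r\sin\beta$ from every zero.

Hence the frames $\Psi_N$ along $\sigma_N$ satisfy the hypothesis of Lemma \ref{lem:ode}, with $h=\Lambda(e^{\ii\theta})$ and with constants independent of $N$. On compact intervals they converge to the frame of $q_\infty$ along its own ray. So $g_N\to g$. Let $[e_j]$ be the top eigenline of $h$. By Lemma \ref{lem:rays}, $g_N[e_j]$ is a vertex of the polygon of $\tilde q_N$, and $g[e_j]$ is the given vertex of $\Gamma_\infty$.

\medskip\noindent\textbf{Step (3): counting vertices.}
Let $(v^N_i)$ be the normal lift of the polygon of $\tilde q_N$. By assumption its inner products $P^N_{i,j}$ converge to the inner products $P_{i,j}$ of a positive $n$-gon. Let $(y_s)$ be a lift of $\Gamma_\infty$. By Step (2), there are a map $\iota:\Z/m\to\Z/n$ and non-zero numbers $\lambda^N_s$ with $\lambda_s^Nv^N_{\iota(s)}\to y_s$. The vertices of a positive polygon are distinct, so $\iota$ is injective. We have
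\begin{equation}\label{eq:gram}
\lambda_s^N\lambda_t^N\,P^N_{\iota(s),\iota(t)}\to\la y_s,y_t\ra .
\end{equation}

Call two indices \emph{close} if their cyclic distance is at most 2. In a positive polygon, two vertices are orthogonal exactly when their indices are close.

Suppose that $s,t$ are not close. Then the limit in \eqref{eq:gram} is non-zero, so $\iota(s),\iota(t)$ are not close. Thus $P_{\iota(s),\iota(t)}>0$, and $\lambda^N_s\lambda_t^N$ has a finite non-zero limit. Since $m\geq7$, this applies to the pairs $(s,s+4)$ and $(s+1,s+4)$. So $\lambda_s^N/\lambda^N_{s+1}$ has a finite non-zero limit for every $s$. Using the pair $(s,s+3)$, we see that $|\lambda^N_s|$ has one too.

Now suppose that $s,t$ are close. Then \eqref{eq:gram} gives $P_{\iota(s),\iota(t)}=0$, so $\iota(s),\iota(t)$ are close. In both $\Z/m$ and $\Z/n$, each index is close to exactly four others. Since $\iota$ is injective, its image contains all four indices close to $\iota(s)$, and in particular $\iota(s)+1$. So $\iota$ is onto, which contradicts $m<n$. \qed

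\appendix

\section{The Toda equations}\label{app:toda}

We prove Proposition \ref{prop:toda}. For a vector-valued function $f$ we use the inequality $\Delta|f|\geq(\Delta f)\cdot f/|f|$, valid where $f\neq0$.

\medskip\noindent\textbf{Decay.}
The function $W_1$ is convex, has a non-degenerate minimum at 0, and grows exponentially in every direction. Hence
$$w\cdot\operatorname{grad}W_1(w)\geq W_1(w)-W_1(0)\geq\tfrac14\kappa\big(|w|^2+|w|^3\big)$$
for some $\kappa>0$. So in a natural coordinate any local solution satisfies $\Delta|w|\geq\kappa(|w|+|w|^2)$. On a flat disc $|x|<t$, compare $|w|$ with the Keller-Osserman barrier $24\kappa^{-1}t^2/(t^2-|x|^2)^2$. This gives
\begin{equation}\label{eq:KO}
|w(0)|\le24/(\kappa t^2).
\end{equation}
Now consider a solution on $\C$, and a point at flat distance $s\geq1$ from the zeros. By \eqref{eq:KO}, $|w|\le C$ on the flat disc of radius $s-\frac12$ about this point. On that disc compare $|w|$ with
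$$Ce^{-\delta s}\big(\cosh(\sqrt\kappa\,\mathrm{Re}\,x)+\cosh(\sqrt\kappa\,\mathrm{Im}\,x)\big),\qquad\delta=\sqrt{\kappa/2}.$$
This gives the decay of $w$. The decay of its derivatives follows from interior estimates.

\medskip\noindent\textbf{Uniqueness.}
If $u,\hat u$ are solutions for the same $q$, then $|u-\hat u|$ is subharmonic, by the convexity of $W_q$. It tends to 0 at infinity, so it vanishes.

\medskip\noindent\textbf{Existence and continuity.}
Convexity also gives $\Delta|u|\geq-4|\operatorname{grad}W_q(0)|$. So on any disc $|u|$ is bounded in terms of its boundary values and $\max|q|$. The same bound holds if the right side of \eqref{eq:toda} is multiplied by a constant in $[0,1]$. By the Leray-Schauder theorem, \eqref{eq:toda} has a solution with zero boundary values on every disc.

On a fixed circle avoiding the zeros of $q$, Equation \eqref{eq:KO} bounds all solutions defined on a fixed larger disc, for all polynomials close to $q$. These solutions are therefore bounded inside the circle, and by elliptic estimates so are their derivatives on compact subsets. Exhausting $\C$ by discs gives existence. The same bounds, together with uniqueness, give the convergence statement. \qed

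\section{Integration along a ray}\label{app:ode}

We prove Lemma \ref{lem:ode}. We look for a solution of $\Psi^{-1}\Psi'=h+\cE$ of the form $e^{rh}\exp\xi(r)$, with $\xi\in\g$ small. The equation becomes
$$\xi'+[h,\xi]=M(\xi)\cE,\qquad M(\xi)=\frac{\ad\xi}{1-e^{-\ad\xi}} .$$
Decompose $\g$ according to the eigenvalues $\lambda$ of $\ad h$, which are real. On $[r_0,\infty)$ consider the integral equations
\begin{align*}
\xi^\lambda(r)&=\int_{r_0}^re^{-\lambda(r-t)}\big(M(\xi)\cE\big)^\lambda(t)\,dt&&\text{if }\lambda>0,\\
\xi^\lambda(r)&=-\int_r^\infty e^{-\lambda(r-t)}\big(M(\xi)\cE\big)^\lambda(t)\,dt&&\text{if }\lambda\le0 .
\end{align*}
The kernels are at most 1. So for $r_0$ large, depending only on $C$ and $\delta$, the right sides define a contraction of a small ball in the supremum norm. Its fixed point solves the differential equation, and the integral equations show that it decays exponentially.

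Two $G$-valued solutions of $\Psi^{-1}\Psi'=h+\cE$ differ by a constant left factor. Hence $\Psi(r)=g\,e^{rh}\exp\xi(r)$, with
$$g=\Psi(r_0)\exp(-\xi(r_0))\,e^{-r_0h}.$$
The fixed point depends continuously on $\cE\in L^1$. In the situation of the last assertion of the lemma, $\cE_N\to\cE$ in $L^1$ by dominated convergence. So $g_N\to g$. \qed

\end{document}
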